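\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}

\title{One Tiling is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm can decide whether a single given prototile tiles the plane, whether or not reflections are allowed. The prototile is a connected union of unit squares. Some of its squares are joined only at corners, so it is not a topological disk. Previously two prototiles were needed, even if they could be disconnected.

We also prove that tiling by translations is undecidable for two such prototiles, down from three. Both numbers are optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

A set of prototiles \emph{tiles the plane} if the plane can be covered by copies of them with disjoint interiors. Berger \cite{Berger} proved that this property is undecidable for Wang tiles, and Golomb \cite{Golomb} transferred the result to polyominoes. In these reductions the number of prototiles is unbounded. With rotations allowed, Ollinger \cite{Ollinger} brought the number down to $5$, Demaine and Langerman \cite{DL3} to $3$, and Stade \cite{Stade} to $2$. The MIT--ULB CompGeom Group \cite{Tromino} obtained $2$ polyominoes, one of them disconnected. Stade also showed that one prototile is enough if it comes with edge-to-edge matching rules.

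We show that one prototile is enough without any matching rules. A \emph{polyplet} is a finite union of closed squares of the unit grid that is connected as a subset of the plane. It differs from a polyomino in that a shared corner counts as a connection.

\begin{theorem}\label{thm:main}
It is undecidable whether a given polyplet tiles the plane. This holds when translations and rotations are allowed, and also when reflections are allowed in addition.
\end{theorem}

For tiling by translations alone, the bound has gone from $11$ prototiles \cite{Ollinger} to $5$ \cite{Kim5}, to $4$ \cite{Stade,YZ}, and to $3$, one of them disconnected \cite{Tromino}. Bhattacharya \cite{Bhattacharya} proved that tiling $\Z^2$ by translates of one finite set is decidable. We settle the remaining case.

\begin{theorem}\label{thm:trans}
It is undecidable whether two given polyplets tile the plane by translations.
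\end{theorem}

Whenever our prototiles tile the plane, they have a tiling aligned with the unit grid. So both theorems also hold for tilings of $\Z^2$ by finite subsets, with quarter turns allowed in Theorem~\ref{thm:main}. Demaine and Langerman \cite{DL1} recently proved that monotiling is undecidable in three dimensions. Their tables for possibly disconnected polycubes have exactly two open entries, and these are the two problems solved here.

Our prototiles have disconnected interiors, as does the corner-connected form of the Socolar--Taylor tile \cite{ST}. We do not settle monotiling by a \emph{simple} polygon, and for simple polygons the bounds of \cite{Stade} are not improved. Table~\ref{tab} gives the comparison.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Motions & Simple polygons & Any unions of squares, & Polyplets,\\
 & & previous best & this paper\\
\hline
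All isometries & $2$ \cite{Stade} & $2$ \cite{Tromino} & $1$\\
Rotations and translations & $2$ \cite{Stade} & $2$ \cite{Tromino} & $1$\\
Translations & $4$ \cite{Stade} & $3$ \cite{Tromino} & $2$\\
\hline
\end{tabular}
\caption{Numbers of prototiles for which tiling the plane is undecidable.}\label{tab}
\end{table}

Both proofs pass through an intermediate problem. Let $\rho$ be the quarter turn and let $C_4=\{\pm1,\pm\rho\}$. For $H=\{1\}$ or $H=C_4$, let $\Gamma_H$ be the group of maps $x\mapsto a+gx$, written $(a,g)$, with $a\in\Z^2$ and $g\in H$. A \emph{layered prototile} is a list $T=(T_1,\dots,T_J)$ of nonempty finite subsets of $\Gamma_H$. Layered prototiles $T^1,\dots,T^k$ \emph{tile} $\Gamma_H$ if there are sets $A^1,\dots,A^k\subseteq\Gamma_H$ such that, for each $j$, the sets $\gamma T^\nu_j$ with $1\le\nu\le k$ and $\gamma\in A^\nu$ partition $\Gamma_H$. The same placements must work in every layer.

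\begin{theorem}\label{thm:layers}
It is undecidable whether a given layered prototile tiles $\Gamma_{C_4}$.
\end{theorem}

Most of the work is in Theorem~\ref{thm:layers}, which is proved in Section~\ref{sec:layers}. In Section~\ref{sec:apps} we turn layered prototiles into polyplets and deduce Theorems~\ref{thm:main} and~\ref{thm:trans}.

\paragraph{Relation to earlier constructions.}
The two-tile construction of \cite{Tromino} shows that tiling a periodic set by trominoes is undecidable, and spends a second prototile on the complement of that set. We follow the first step, but need a version with additional properties, which we prove from scratch. The main new idea replaces the second prototile: the horizontal and the vertical copies of one prototile force each other to cover a prescribed periodic set.

Combining several tiling equations into one, and subtracting equations to force periodicity, are ideas of Greenfeld and Tao \cite{GT2,GTP}. Our alignment of tiles is in the spirit of \cite{Golomb,MSS}, and making the tiles connected is a planar analogue of a reduction of Kim \cite{Kim2}. The dominoes in Section~\ref{sec:trans} play the role of the staples in \cite{DL3,Stade}. The proofs use two outside results: Berger's theorem, and a theorem of Conway and Lagarias \cite{CL} stated in Section~\ref{sec:fill}.

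\section{Monotiling with layers is undecidable}\label{sec:layers}

Fix a finite set of Wang tiles. We convert it into a network of linear constraints, then into a periodic set to be tiled by triangles, and finally into a layered prototile. Every step is computable.

\subsection{Networks}

Let $\A=\Z^3/\Z(1,1,1)$, and let $t_0,t_1,t_2$ be the images of the standard basis vectors, with indices read modulo $3$. Any two of them form a basis of $\A$. We write $(x,y)$ for $xt_0+yt_1$, so that $t_2=(-1,-1)$.

A \emph{network} is a graph in which every oriented edge $pq$ is labeled by a subset of $\A$. Reversing an edge negates its label. A \emph{solution} is a map $h$ from the vertices to $\A$ such that $h(q)-h(p)$ lies in the label of $pq$ for every edge. We use three kinds of edges:
\begin{itemize}
\item A \emph{rigid} edge has label $\{s\}$ or $\{s,s+t_0\}$ for some $s\in\A$.
\item A \emph{line} edge of color $c$ has label $\Z t_c$. For $c=0,1,2$, it says that its ends have the same value of $y$, $x$, $x-y$ respectively.
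\item A \emph{free} edge has label $\A$.
\end{itemize}
The \emph{diagonal grid} has vertices $(j,k)\in\Z^2$ with $j\equiv k\pmod 2$, and joins $(j,k)$ to $(j\pm1,k\pm1)$.

\begin{lemma}\label{lem:network}
We can compute a network on the diagonal grid and a finite set $K\subset\A$ such that:
\begin{enumerate}
\item The labels have periods $(2m_1,0)$ and $(0,m_2)$, where $m_1$ is a power of $3$ and $m_2\ge2$ is a power of $2$.
\item There is no cycle of rigid edges.
\item If the Wang tiles tile the plane, then there is a solution with values in $K$.
\item If there is a solution, then the Wang tiles tile the plane.
\end{enumerate}
\end{lemma}

\begin{proof}
A Wang tiling is the same as a choice of $\xi_{v,\tau}\in\{0,1\}$, for $v\in\Z^2$ and Wang tiles $\tau$, that satisfies the following equations. First, $\sum_\tau\xi_{v,\tau}=1$ for each $v$. Second, for adjacent $v,v'$ and each edge color, the sum of $\xi_{v,\tau}$ over the tiles showing that color towards $v'$ equals the sum of $\xi_{v',\tau}$ over the tiles showing it towards $v$.

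We express these equations by a $\Z^2$-periodic network. Take an \emph{origin} vertex $o_v$ for each $v$. Join the origins of adjacent sites by two line edges, of colors $0$ and $1$. All origins then have the same value, which we may take to be $0$. An integer $n$ will be represented by a vertex with value $(n,0)$. The variable $\xi_{v,\tau}$ is a vertex attached to $o_v$ by an edge labeled $\{0,t_0\}$, and the constant $1$ is a vertex attached by an edge labeled $\{t_0\}$. Two integers are made equal by a line edge of color $1$. To add integers $m$ and $n$, use three new vertices:
\begin{itemize}
\item $p$ is joined to an origin by color $1$ and to $n$ by color $2$, so $h(p)=(0,-n)$;
\item $q$ is joined to $m$ by color $1$ and to $p$ by color $0$, so $h(q)=(m,-n)$;
\item $r$ is joined to an origin by color $0$ and to $q$ by color $2$, so $h(r)=(m+n,0)$.
\end{itemize}
This network has a solution if and only if there is a Wang tiling, and then it has one with values in $\{-1,0,1\}^2$.

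Draw the network periodically, with polygonal edges in general position. The rigid edges form disjoint stars, so we can draw them without crossings. Suppose that two line edges of the same color cross. Near the crossing, replace a short piece of one of them, say $pq$, by two parallel line edges of the other two colors. The two new vertices must have equal values, and may be given the value $h(p)$, so the constraint on $p$ and $q$ is unchanged. Now all crossings involve two different colors $c,c'$, and we place a vertex at each crossing. This does not change the constraints on the old vertices either, because a coset of $\Z t_c$ meets a coset of $\Z t_{c'}$ in exactly one point. The values needed at the new vertices lie in a computable finite set.

We now have a periodic plane graph. Lay a sufficiently fine diagonal grid over it, with periods as in (1). Replace each vertex, together with the adjacent halves of its edges, by a finite tree of grid edges labeled $\{0\}$. Do this periodically, so that the trees are disjoint and each original edge becomes one grid edge between two trees. That grid edge keeps the original label, and all unused grid edges are free. The rigid edges still form a forest.
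\end{proof}

\subsection{Rooms and walls}\label{sec:rooms}

We use the triangular lattice $\T=\{(i,y)\in\Z^2:i\equiv y\pmod2\}$. We call $i$ the \emph{index} of a point, $y$ its \emph{row}, and $i\bmod3$ its \emph{color}. A \emph{trimer} is a subset of $\T$ of the form
\[\{(i-1,y),\ (i+1,y),\ (i,y+1)\}\quad\text{or}\quad\{(i-1,y),\ (i+1,y),\ (i,y-1)\}.\]
The \emph{weight} of a finite set is the sum of $t_c$ over the colors $c$ of its points. Every trimer has weight $0$. Two consecutive rows form a \emph{strip}. A strip has one point of each index, and any three consecutive points of a strip form a trimer.

We build a periodic set $E\subset\T$ that can be tiled by trimers exactly when the Wang tiles tile the plane. It depends on a multiple $M$ of $3$, a spacing $L$, and a power $P$ of $3$, all fixed below.

Divide the rows into \emph{storeys} of $M$ strips, separated by \emph{walls} of one strip. Wall $k$ lies between storeys $k$ and $k+1$. Number the strips in each storey by $s=0,\dots,M-1$ from the bottom, and let $\bar s\in\{0,1,2\}$ be the residue of $s$ modulo $3$. For each vertex $(j,k)$ of the diagonal grid, storey $k$ has a \emph{room}, consisting of the points of strip $s$ with
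\[jP+9+\bar s\le i<(j+2)P+\bar s\qquad(0\le s<M).\]
Each room has weight $0$. In each strip, consecutive rooms are separated by nine points, which form three trimers.

Divide wall $k$ into \emph{segments} $jP\le i<(j+1)P$. Such a segment corresponds to the grid edge whose ends have first coordinates $j,j+1$ and second coordinates $k,k+1$ in some order. We orient this edge from left to right. The rooms correspond to the faces of the grid, and a segment separates the rooms of the two faces that meet along its edge.

We cut each segment into consecutive pieces of three kinds:
\begin{itemize}
\item \emph{Plain trimers}.
\item \emph{Doors}. A door is a trimer whose middle point, the \emph{neck}, is in the upper row of the wall. Its color is the color of its neck.
\item \emph{Bumps}. A bump is a single point, and is \emph{upper} or \emph{lower} according to its row. A bump of index $i$ forms a trimer with the points of indices $i\pm1$ in the nearest row of the room above or below it, respectively.
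\end{itemize}
Let $E$ be the union of the rooms and doors, minus the trimers of the bumps. By construction, \emph{the complement of $E$ can be tiled by trimers}.

Any prescribed list of doors and upper bumps, with prescribed colors, can be made to appear along a segment. Indeed, a lower bump advances the current color by one, while a plain trimer preserves the color and switches the row. So it suffices to insert plain trimers, together with at most two lower bumps before each item and two at the end.

Each door will be either \emph{open} or \emph{closed}. The \emph{flow} of a segment is the total weight of its upper bumps and of the necks of its open doors. Choose $\kappa$ so that all differences of elements of $K$ lie in $[-\kappa,\kappa]^2$. Note that every element of $\A$ is a nonnegative combination of $t_0,t_1,t_2$. We choose the list according to the label of the edge:
\begin{itemize}
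\item For $\{s\}$, take upper bumps of total weight $s$. For $\{s,s+t_0\}$, add a door of color $0$.
\item For $\Z t_c$, start with a \emph{toggle}: a door of color $c$, an upper bump of color $c+1$, and another door of color $c$. Add $2\kappa$ further doors of color $c$. Then add upper bumps until all the upper bumps have total weight $-(\kappa+1)t_c$.
\item For $\A$, concatenate the lists for $\Z t_0$ and $\Z t_1$.
\end{itemize}
The flow always lies in the label. Conversely, every element of the label that lies in $[-\kappa,\kappa]^2$ is attained as the flow with exactly one door open in each toggle.

Let $N$ bound the number of doors and bumps, upper and lower, in any four segments. It depends only on the lists. Set $M=3(N+3)$ and $L=30\cdot3^M+20$. Take $P$ large enough that the doors and bumps around each room can be placed at least $L$ apart in index, and at least $L$ from the ends of the room. For example, put them in the second fifth of each segment in even walls, and in the fourth fifth in odd walls. Making these choices periodically, we get a set $E$ with periods
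\begin{equation}\label{eq:periods}
(2m_1P,\,0)\quad\text{and}\quad(0,\,2m_2(M+1)).
\end{equation}

\begin{lemma}\label{lem:sound}
If $E$ can be tiled by trimers, then the network has a solution.
\end{lemma}

\begin{proof}
Only two trimers in $E$ contain a given neck: the door itself, and the trimer formed with the two points above the neck. Call the door closed if the tiling uses the first, and open if it uses the second.

Assign the upper bumps and the necks of open doors to the room above. Assign the lower bumps and all other points of doors to the room below. A room together with its assigned points is a disjoint union of trimers, so the assigned points have weight $0$. A whole segment also has weight $0$. Hence a segment with flow $\Phi$ contributes $\Phi$ to the room above and $-\Phi$ to the room below.

So the two flows below each room have the same sum as the two flows above it. That is, the flows sum to zero around every face of the grid. Therefore there is a map $h$ on the vertices whose increment along each edge is the flow, and $h$ is a solution.
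\end{proof}

\subsection{Filling a room}\label{sec:fill}

We tile a room from left to right. The \emph{front} of a strip is its first uncovered index. The colors of the $M$ fronts, read from bottom to top, form a \emph{word} over $\{0,1,2\}$. Any front can be advanced by $3$ without changing the word. We start with the word $w_0=(012)^{M/3}$, and we can finish the room if we arrive near its right end with the same word.

A \emph{block} is three consecutive distinct letters. It is \emph{increasing} if it is a cyclic shift of $012$, and \emph{decreasing} otherwise. There are two kinds of moves.

\paragraph{Rotating a block.}
Consider three strips occupying rows $y$ to $y+5$, and let $i\equiv y+1\pmod 2$. The trimers
\[\{(i,y+1),(i-1,y+2),(i+1,y+2)\}\quad\text{and}\quad\{(i,y+3),(i+2,y+3),(i+1,y+4)\}\]
advance the fronts from $(i,i-1,i+1)$ to $(i+1,i+3,i+2)$. If the second trimer is replaced by $\{(i-2,y+3),(i,y+3),(i-1,y+4)\}$, they advance the fronts from $(i,i-2,i-1)$ to $(i+1,i+2,i)$. We may choose $i$ of any color, so any block can be shifted cyclically.

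\paragraph{Reversing two blocks.}
Conway and Lagarias \cite{CL} proved that a triangular array with $n$ points on each side can be tiled by trimers if and only if $n\equiv0,2,9,11\pmod{12}$. An upright array with $n=12$ occupies six strips. For $s=0,\dots,5$, it advances the front of the $s$th of them from $i+2s$ to $i+23-2s$. After suitable rotations, it therefore turns any two adjacent decreasing blocks into two increasing blocks. An upside-down array does the opposite.

\medskip
The \emph{class} of a word $w$ is $[w]=(n,\iota)\in\Z^3\times\Z/2$. Here $n$ counts the occurrences of each letter, and $\iota$ is the parity of the number of inversions for the order $0<1<2$. Both moves preserve the class, since an increasing block has an even number of inversions and a decreasing block has an odd number.

\begin{lemma}\label{lem:shuffle}
If two words have the same class and each contains two disjoint blocks, then a sequence of moves takes one to the other.
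\end{lemma}

\begin{proof}
Every move can be undone by moves. Let $\{a,b,c\}=\{0,1,2\}$. The identity $(abc)\,a=a\,(bca)$, combined with rotations, lets a block travel past any letter. So both words can be brought to the form $u\beta_1\beta_2$, where $\beta_1,\beta_2$ are blocks.

The identity $ab\,(cba)=(abc)\,ba$ exchanges two adjacent distinct letters of $u$. It needs a block of one particular type, and changes the type of that block. If neither $\beta_1$ nor $\beta_2$ has the required type, we first reverse both. Thus $u$ can be rearranged freely, and we may assume that it is the same for both words.

Since the classes agree, the numbers of decreasing blocks now have the same parity. We finish by reversing the two blocks or exchanging them if necessary, and then rotating.
\end{proof}

At most $3^M$ moves are needed, and each move can be made while advancing the largest front by at most $30$. So Lemma~\ref{lem:shuffle} can be applied between any two positions at distance at least $L$.

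The classes lie in the group with multiplication
\[(n,\iota)(n',\iota')=\Big(n+n',\ \iota+\iota'+\sum_{c>c'}n_cn'_{c'}\Big),\]
and $[ww']=[w][w']$. If the entries of $n$ sum to zero, then exchanging these two factors changes the parity coordinate by $\sum_{c\ne c'}n_cn'_{c'}\equiv n\cdot n'\pmod2$.

\begin{lemma}\label{lem:complete}
If the network has a solution with values in $K$, then $E$ can be tiled by trimers.
\end{lemma}

\begin{proof}
Open doors so that each flow is the increment of the solution, with one door open in each toggle. Use every closed door as a trimer. At an open door with neck $(i,y)$, use the trimers
\[\{(i,y),(i-1,y+1),(i+1,y+1)\}\quad\text{and}\quad\{(i-1,y-1),(i+1,y-1),(i,y-2)\}.\]
What remains are the rooms, with some \emph{dents} in their top and bottom rows. Let $e_0,e_1,e_2$ be the standard basis of $\Z^3$, and put $\delta_c=e_c-e_{c+1}$. There are three kinds of dents.
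\begin{itemize}
\item An upper bump or open door of index $i$ removes $(i\pm1,y)$ from the bottom row $y$ of the room above. Arrange for the two lowest fronts to be $i-1$ and $i+1$, and add the trimer $\{(i,y+1),(i+2,y+1),(i+1,y+2)\}$. These fronts become $i+3$ and $i+2$. The letter counts change by $\delta_i$.
\item A lower bump of index $i$ removes two points from the top row of the room below. We treat it in the same way, upside down. The counts change by $\delta_i$.
\item An open door of index $i$ removes the point of index $i$ from the top row of the room below. Arrange for the highest front to be $i$. It becomes $i+1$, and the counts change by $-\delta_i$.
\end{itemize}
By the choice of $M$, every letter occurs at least three times throughout. So the current class always contains a word with the required prefix or suffix and two further disjoint blocks; the type of one block is used to set the parity. By Lemma~\ref{lem:shuffle} we can reach this word before the next dent. Hence we can pass all the dents.

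Passing a bottom dent multiplies the class on the left, and passing a top dent multiplies it on the right. The multiplier depends only on the kind and color of the dent. Let $\delta\colon\A\to\Z^3$ be the linear map with $\delta(t_c)=\delta_c$. A segment with flow $\Phi$ changes the counts of the room above by $\delta(\Phi)$. Its bumps have total weight $0$, so it changes the counts of the room below by $-\delta(\Phi)$. The flows come from a solution, so every room ends with the same counts as $w_0$. Call a room \emph{bad} if it ends with the wrong parity.

Now switch which door of a toggle of color $c$ is open. The flow does not change. In the room above, a multiplier with counts $\delta_c$ is exchanged with one with counts $\delta_{c+1}$. The wall between the two doors has weight $0$, so the lower bumps there have total weight $-t_{c+1}$. Hence in the room below, a multiplier with counts $-\delta_c$ is exchanged with a product with counts $-\delta_{c+1}$. Since $\delta_c\cdot\delta_{c+1}=-1$, the final parity changes in both rooms.

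Join two rooms if they are separated by a segment with a toggle, that is, by a non-rigid edge. Every component of this graph is infinite, since the boundary of a finite component would contain a cycle of rigid edges. Given a finite set of rooms, we can repair each bad room in it by switching toggles along a path that ends outside the set. By compactness, there is a choice of toggles for which no room is bad. Then Lemma~\ref{lem:shuffle} returns every room to the word $w_0$, which completes the tiling.
\end{proof}

\subsection{A symmetric periodic set}

From now on, ``tiled by $\pm W$'' means partitioned into translates of $W$ and $-W$.

\begin{lemma}\label{lem:symmetric}
We can compute $n\ge1$, an $n$-periodic set $D\subset\Z$, a set $Q\subset\{0,\dots,n-1\}$ containing $0$, and a three-point set $W\subset\Z^2$ with the following properties. Put $B=D\times n\Z$.
\begin{enumerate}
\item $D=-D$, and every integer is uniquely a sum of an element of $D$ and an element of $Q$.
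\item $B$ contains a translate of $W$ and a translate of $-W$.
\item $B$ can be tiled by $\pm W$ if and only if the Wang tiles tile the plane.
\end{enumerate}
\end{lemma}

\begin{proof}
In the basis $(2,0),(1,1)$ of $\T$, the periods \eqref{eq:periods} have coordinates $(m_1P,0)$ and $m_2(M+1)\cdot(-1,2)$. Here $m_1P$ is a power of $3$, and $m_2(M+1)$ is prime to $3$. So the quotient of $\T$ by these periods is cyclic, say of order $n_0$. We can therefore identify $\T$ with $\Z^2$ so that $E=E_0\times\Z$ for an $n_0$-periodic set $E_0\subset\Z$. The trimers become the translates of $\pm V$ for a three-point set $V$. By Lemmas~\ref{lem:network}, \ref{lem:sound} and~\ref{lem:complete}, $E_0\times\Z$ can be tiled by $\pm V$ if and only if the Wang tiles tile the plane. Its complement and the whole of $\Z^2$ can always be tiled by $\pm V$.

Choose distinct odd primes $p,q$ not dividing $n_0$, and let $n=n_0pq$. For $\varepsilon=\pm1$, put $f(x)=\varepsilon$ if $x\equiv\varepsilon\pmod p$ and $\varepsilon x\in E_0$. Put $f(x)=0$ for all other $x\in\Z$. The function $f$ is odd and has period $n_0p$. So (1) holds for
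\[D=\{x:x\equiv f(x)\!\!\pmod q\},\qquad Q=\{0,\ n_0p,\ \dots,\ (q-1)n_0p\}.\]

Choose $m>0$ with $m\equiv1\pmod{n_0}$ and $m\equiv0\pmod{pq}$, and let $W=\{(mx,ny):(x,y)\in V\}$. A translate of $\pm W$ in $B$ lies in a single set $(c+m\Z)\times n\Z$, so these sets are tiled independently. For each $c$, the set $\{z:c+mz\in D\}$ is $\varnothing$, $\Z$, or a translate of $\pm E_0$ or of its complement. It is $E_0-c$ when $c\equiv1\pmod{pq}$, which gives (3). It is $\Z$ when $c=0$, which gives (2).
\end{proof}

\subsection{Tests}

We identify sets with their indicator functions and write $*$ for convolution. A \emph{test} is a pair of sets $U,U'\subset\{0,\dots,2n-1\}^2$ such that
\[B*U+(\rho B)*U'=1.\]
There are finitely many tests, and we can list them. Note that $\rho B=n\Z\times D$.

\begin{lemma}\label{lem:tests}
Suppose that $F,F'\colon\Z^2\to\Z_{\ge0}$ satisfy $F*U+F'*U'=1$ for every test $(U,U')$. Then $F$ is the indicator function of a translate of $B$.
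\end{lemma}

\begin{proof}
Write $I=\{0,\dots,n-1\}$. By Lemma~\ref{lem:symmetric}(1), $(Q\times I,\varnothing)$ is a test. It remains a test if the point $(0,0)$ is replaced by $(n,0)$ or by $(0,n)$. Subtracting the corresponding equations shows that $F$ has periods $(n,0)$ and $(0,n)$. The test $(\varnothing,I\times Q)$ gives the same for $F'$. So we may work in $(\Z/n)^2$.

The pair $(Q\times I,\varnothing)$ also remains a test if its row $Q\times\{0\}$ is shifted by $(1,0)$. So the function $C=F*(Q\times\{0\})$ is constant on each row. By the original test, $C$ sums to $1$ on each column. Hence $C$ is the indicator of a single row, and $F$ vanishes outside that row. In the same way, $F'*(\{0\}\times Q)$ is the indicator of a single column. Translate $F$ and $F'$ together so that this row and this column pass through the origin.

Finally, take $U=\{0\}\times I$ and $U'=(I\setminus D)\times Q$. This is a test, because $B*U=D\times\Z$ and $(\rho B)*U'=(\Z\setminus D)\times\Z$. Applied to $F$ and $F'$, it says that $F(x,0)$ is $1$ for $x\in D$ and $0$ for $x\notin D$. So $F=B$.
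\end{proof}

\subsection{Final verification}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Our layered prototile has one layer for each test $(U,U')$, namely
\[\{(w+ku,\,k):w\in W,\ u\in U,\ k=\pm1\}\ \cup\ \{(w+ku',\,k):w\in W,\ u'\in U',\ k=\pm\rho\}.\]
No element is listed twice. Indeed, $B*U\le1$ and $(\rho B)*U'\le1$, while $B$ contains translates of $\pm W$ and $\rho B$ contains translates of $\pm\rho W$.

For $A\subseteq\Gamma_{C_4}$ and $g\in C_4$, let $A_g=\{a:(a,g)\in A\}$, and put
\[F_g=A_g*(gW)+A_{-g}*(-gW).\]
The group law is $(a,h)(x,k)=(a+hx,hk)$. So the copies of the layer placed at $A$ partition $\Gamma_{C_4}$ if and only if
\begin{equation}\label{eq:layer}
F_g*(gU)+F_{\rho g}*(gU')=1\qquad\text{for all }g\in C_4.
\end{equation}

Suppose that the Wang tiles tile the plane. Then $B$ is tiled by translates of $W$ and $-W$, at some sets of positions $A_1$ and $A_{-1}$. Put $A_{\rho}=\rho A_1$ and $A_{-\rho}=\rho A_{-1}$. Since $B=-B$, we have $F_g=gB$ for all $g$. So \eqref{eq:layer} is the defining equation of the test, rotated by $g$.

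Conversely, suppose that \eqref{eq:layer} holds for every test. Take $g=1$ and apply Lemma~\ref{lem:tests}. It shows that $A_1*W+A_{-1}*(-W)$ is the indicator of a translate of $B$. So $B$ can be tiled by $\pm W$, and the Wang tiles tile the plane by Lemma~\ref{lem:symmetric}. The theorem follows from the undecidability of Wang tiling \cite{Berger}.
\end{proof}

\section{From layers to polyplets}\label{sec:apps}

\subsection{Simulating layers geometrically}\label{sec:geometry}

Together with Theorem~\ref{thm:layers}, the following lemma proves Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:geometry}
Let $H=\{1\}$ or $H=C_4$. Given layered prototiles $T^1,\dots,T^k$ in $\Gamma_H$, we can compute polyplets $X^1,\dots,X^k$ such that:
\begin{enumerate}
\item If the $T^\nu$ tile $\Gamma_H$, then the $X^\nu$ tile the plane using integer translations and rotations in $H$.
\item If the $X^\nu$ tile the plane using arbitrary isometries, then the $T^\nu$ tile $\Gamma_H$.
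\end{enumerate}
\end{lemma}

\begin{proof}
If $H=C_4$, first give each $T^\nu$ the extra layer $T^\nu_1\cdot(0,\rho)$. This imposes the same condition as the first layer. Let $J$ be the resulting number of layers.

\emph{Drawing the layers.} Identify the plane with $\mathbb{C}$. Let $\mu$ be a large odd integer and $\lambda=(1+i)(\mu+i)$. Let $(a,g)\in\Gamma_{C_4}$ act by $z\mapsto\lambda a+gz$. This action preserves the unit grid. Color a square black if its center is $(1+i)(\frac12+z)$ with $z\in\Z[i]$, and white otherwise. Quarter turns exchange the two colors.

Since $\Z[i]/(\mu+i)\cong\Z/(\mu^2+1)$, the black squares with $z=0,1,\dots,\mu^2$ represent all black squares modulo $\lambda\Z[i]$. The half turn acts on them by $z\mapsto-1-z$ modulo $\mu^2+1$, which has no fixed point because $\mu^2+1$ is even. So $\Gamma_{C_4}$ acts freely on the squares, and the squares with $0\le z<(\mu^2+1)/2$ represent each orbit once.

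These squares form a diagonal chain, joined corner to corner. Cut it into $J$ chains of at least $\mu^2/(3J)$ squares each. Translate each chain by an element of $\lambda\Z[i]$ so that its midpoint is within $|\lambda|$ of the origin. Let $S_j$ be the $j$th chain if $H=C_4$, and the union of its four rotations if $H=\{1\}$. Then every square lies in exactly one set $\gamma S_j$ with $\gamma\in\Gamma_H$. Put
\[Y^\nu=\bigcup_{j}\ \bigcup_{\tau\in T^\nu_j}\tau S_j.\]
The copies $\gamma Y^\nu$ with $\gamma\in A^\nu$ tile the plane if and only if the sets $A^\nu$ give a tiling of $\Gamma_H$ by the $T^\nu$.

The set $Y^\nu$ is a union of chains, and both diagonal directions occur. Each chain has length of order $\mu^2$ and has its midpoint within $O(\mu)$ of the origin. So for large $\mu$, any two perpendicular chains cross, at a shared corner. Hence $Y^\nu$ is connected.

\emph{Forcing alignment.} Number the $\Gamma_H$-orbits of pairs (square, side) from $1$ to $r$. Enlarge the picture by the factor $20r$. Consider a square $\sigma$ and one of its sides, in orbit number $s$. Rotate and translate the coordinates so that $\sigma=[-20r,0]\times[0,20r]$ and the chosen side is on the right. Transfer two sets from the neighboring square to $\sigma$: the \emph{tab} $[0,1]\times[3r,3r+1]$, and the L-shaped \emph{key}
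\[[1,r+1]\times[3r+1,3r+2]\ \cup\ [1,2]\times[3r+1,4r+s+1].\]
The key touches the tab at a corner. It has no symmetry, and its area is $2r+s-1\in[2r,3r)$. Make this transfer for all squares and sides. The different transfers do not interfere.

The \emph{body} of $\sigma$ is what remains of $\sigma$, together with its four tabs. It has connected interior and area greater than $3r$, and it contains the four corners of $\sigma$. It encloses four holes, each occupied by a key of a neighbor. The \emph{piece} of $\sigma$ is its body together with its four keys. The pieces are connected, they tile the plane, and $\Gamma_H$ permutes them in the same way as the squares. Let $X^\nu$ be the union of the pieces of the squares of $Y^\nu$. This is a polyplet, and (1) holds.

For (2), take any tiling by congruent copies of the $X^\nu$. Call a copy \emph{aligned} if it is placed by an element of $\Gamma_H$. After moving the tiling, we may assume that some copy is aligned. Cut all the copies into their bodies and keys.

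Suppose that the piece of $\sigma$ belongs to an aligned copy, and consider a hole in its body. Bodies and keys have connected interiors, so the hole is exactly filled by some of them. By area, it is filled by a single key, from the same orbit as the intended one. Keys have no symmetry, so the copy containing this key is aligned and contains the piece of the corresponding neighbor of $\sigma$. By induction, every piece belongs to an aligned copy. The pieces cover the plane, so all copies are aligned. This gives a tiling by copies $\gamma Y^\nu$, and hence a tiling of $\Gamma_H$.
\end{proof}

\subsection{Translational tiling}\label{sec:trans}

This construction does not use Section~\ref{sec:layers}. We first encode Wang tiles by differences of integers. Let $\mathcal N=\{-2,\dots,2\}^2\setminus\{0\}$.

\begin{lemma}\label{lem:differences}
Given Wang tiles, we can compute a positive multiple $R$ of $4$ and finite sets $D_e\subset4\Z$ for $e\in\mathcal N$ with the following property. Call $h\colon\Z^2\to\Z$ \emph{valid} if $h(v+e)-h(v)\in D_e$ for all $v$ and $e$. If there is a valid $h$, then the Wang tiles tile the plane. If they tile the plane, then there is a valid $h$ with values in $4\Z\cap[0,R]$.
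\end{lemma}

\begin{proof}
A \emph{symbol} consists of a position in $(\Z/3)^2$ and a Wang tile. Give the symbols $\alpha$ distinct codes $s(\alpha)$ of the form $4\cdot8^j$ with $j\ge0$, and let $R$ be the largest code. A signed sum of at most six codes vanishes only if its terms cancel in pairs. Call $(\alpha,\beta)$ \emph{$e$-allowed} if the position of $\beta$ is that of $\alpha$ plus $e$ and, when $e$ is $(1,0)$ or $(0,1)$, the tile of $\beta$ fits at offset $e$ from that of $\alpha$. This implies $\alpha\ne\beta$. Let $D_e$ be the set of differences $s(\beta)-s(\alpha)$ over the $e$-allowed pairs. The codes of a Wang tiling then form a valid function.

Conversely, let $h$ be valid. Take a $3\times3$ window and a point $x$ in it. For each other point $y$ of the window, $h(y)-h(x)=s(\beta_y)-s(\alpha_y)$ for a unique pair with $\alpha_y\neq\beta_y$. For two such points $y,z$, the difference $h(z)-h(y)$ also has this form. So the pairs of $y$ and $z$ agree in exactly one coordinate. It must be the same coordinate for all $y,z$, since $(\alpha,\beta')$ and $(\alpha',\beta)$ disagree in both coordinates when $\alpha\neq\alpha'$ and $\beta\neq\beta'$.

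So on the window we have $h=c+\varepsilon\,s\circ\phi$, with a constant $c$, a sign $\varepsilon$, and an injective map $\phi$ to the symbols. Any three points of the window determine $\varepsilon$, by the coordinate in which their pairs agree. They then determine $c$ and their own symbols. Adjacent windows share six points, so one formula $h=c+\varepsilon\,s\circ\phi$ holds on all of $\Z^2$. The tiles of the symbols $\phi(\varepsilon v)$ form a Wang tiling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
By Lemma~\ref{lem:geometry}, it suffices to construct two layered prototiles in $\Z^2$. List as $(e^k,\eta_k)$, for $1\le k<m$, all pairs with $e^k\in\mathcal N$ and with $\eta_k\in[-R,R]$ an even integer outside $D_{e^k}$. Put $S=8R$ and $\ell=mS+R+3$, so that $\ell$ is odd. Let $\Delta=\{(0,0),(1,0)\}$ be the domino. Let $V$ be the disjoint union of:
\begin{itemize}
\item the \emph{bar} $\{0,\dots,S\}\times\{0\}$, which has odd length;
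\item the \emph{ruler} dominoes $\Delta+(kS+1,0)$, for $1\le k\le m$;
\item two \emph{probes} for each $1\le k<m$: the domino $\Delta_k=\Delta+(kS+4R+1,0)$ and the domino $\Delta_k+(2\ell e^k_1+\eta_k,\ e^k_2)$.
\end{itemize}
Put $U_1=\{(0,0),(\ell,0)\}$ and $U_2=\{(0,0),(\ell,1)\}$. The two layered prototiles are
\[(V+U_1,\ V+U_2)\qquad\text{and}\qquad(\Delta+U_1,\ \Delta+U_2).\]
These sums are direct, because all first coordinates in $V$ and $\Delta$ lie in $[0,\ell)$ modulo $2\ell$.

Placements $A,A'$ give a tiling if and only if $F=A*V+A'*\Delta$ satisfies $F*U_1=F*U_2=1$. Subtracting the two equations shows that $F$ is invariant under $(0,1)$. So they say exactly that $F$ is the indicator of a set $G\times\Z$, where $G$ contains exactly one of $x$ and $x+\ell$ for each $x\in\Z$. Thus the question is whether some such set $G\times\Z$ can be tiled by translates of $V$ and $\Delta$.

Suppose that $h$ is valid, with values in $4\Z\cap[0,R]$. Take $G=\{0,\dots,\ell-1\}+2\ell\Z$, and place a copy of $V$ at
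\begin{equation}\label{eq:place}
(2\ell v_1+h(v),\ v_2)\qquad(v\in\Z^2).
\end{equation}
Consider the run of $\ell$ points that starts at $(2\ell v_1,v_2)$. It contains the bar, the ruler and the first probes of copy $v$. For each $k$, it also contains the $k$th second probe of copy $v-e^k$. The two $k$th probes lie strictly between ruler dominoes $k$ and $k+1$. They start at odd offsets in the run, and these offsets differ because $h(v)-h(v-e^k)\neq\eta_k$. So nothing overlaps. The bar starts at an even offset, and all the dominoes lie to its right and start at odd offsets. The uncovered intervals therefore have even length, and copies of $\Delta$ fill them.

Conversely, suppose that $G\times\Z$ is tiled. The set $G$ has period $2\ell$, has $\ell$ points in each period, and has no run longer than $\ell$. So it has a maximal run $I$ of odd length. For each $v\in\Z^2$, the run $(I+2\ell v_1)\times\{v_2\}$ cannot be filled by dominoes alone, so it contains the bar of a copy of $V$. Choose such a copy, and write its position as \eqref{eq:place} with $h(v)\in I$.

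Every integer $d$ with $|d|\le mS+2=\ell-R-1$ is the difference of two first coordinates in the bar and ruler. No two elements of $G$ differ by $\ell$ modulo $2\ell$. Hence $h(v)-h(v')\not\equiv\ell+d\pmod{2\ell}$ for all such $d$. Since $|h(v)-h(v')|<\ell$, this gives $|h(v)-h(v')|\le R$ for all $v,v'$.

Suppose that $\eta=h(v+e)-h(v)$ is not in $D_e$. If $\eta$ is even, then $(e,\eta)$ is on our list. If $\eta$ is odd, then one of $\eta\pm1$ is congruent to $2$ modulo $4$ and lies in $[-R,R]$, so it is on the list with $e$. In both cases there is a $k$ with $e^k=e$ and $|\eta_k-\eta|\le1$. Then the $k$th second probe of copy $v$ overlaps the $k$th first probe of copy $v+e$, a contradiction. So $h$ is valid, and Lemma~\ref{lem:differences} completes the reduction from Wang tiling.
\end{proof}

\section{Conclusion}

For unions of grid squares, the number of prototiles needed for undecidability in the plane is now known exactly: one with rotations, and two without. Non-tileability of $\Z^2$ can always be certified on a finite region, and doubly periodic tilings can be found by search. So Theorem~\ref{thm:trans} also implies that some pair of finite sets tiles $\Z^2$ by translations, but never doubly periodically.

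The main question left open is whether monotiling is undecidable for a simple polygon. Our method does not reach this case. The layers in Section~\ref{sec:geometry} must cross one another, and tiles with disjoint interiors can cross only at pinch points. We also do not know whether translational tiling is undecidable for two or three simple polygons, or whether Theorem~\ref{thm:main} holds when the half turn is the only rotation allowed.

\section{AI Statement}

This paper was produced by an AI model. The proofs have not been formally verified.

\end{document}
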